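\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm,geometry}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremNL}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\newtheorem{construction}[theorem]{\textbf{Construction}}

\begin{document}

\title{A Clifford theorem for general twists of semistable bundles}
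\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Raynaud showed that a semistable vector bundle of slope $g-1$ on a curve of genus $g$ can have sections after every twist by a line bundle of degree $0$, so that it has no theta divisor. We determine how many sections can survive. On every smooth complex curve, the supremum of their number divided by the rank lies within $1/2$ of $\sqrt{g/8\pi}$. Clifford's theorem gives only $(g+1)/2$.

We deduce this from an inequality that controls the general twists of all degrees at once. The inequality holds in any characteristic, and on every complex curve it is attained by Raynaud's bundle of rank $2^g$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is about the cohomology of $E\otimes L$, where $E$ is a semistable vector bundle of rank $r$ on a smooth curve $C$ of genus $g$, and $L$ is a general line bundle of a given degree. When $r=1$, one of the groups $H^0(E\otimes L)$ and $H^1(E\otimes L)$ vanishes. This is the reason why the Jacobian has a theta divisor. In any rank, if $E$ has slope $g-1$, the determinant of cohomology has a canonical section with zero locus
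\[
\Theta_E:=\{L\in \Pic^0(C)\colon H^0(E\otimes L)\neq 0\},
\]
and $\Theta_E$ is a divisor exactly when the general twist of $E$ has no cohomology.

Raynaud \cite{raynaud} proved that the expected vanishing holds in rank $2$, and in rank $3$ when $g=2$. He also discovered that it fails in higher rank on every curve of genus at least $2$. The bundles with $\Theta_E=\Pic^0(C)$ give the base points of the determinant linear system on the moduli space of bundles; see \cite{beauville} for a survey and \cite{popa} for further examples. The same failure of vanishing, for exterior powers of kernel bundles, is responsible for the counterexamples to the minimal resolution conjecture in \cite{fmp}.

These examples leave open the question of how large the failure can be. In slope $g-1$ it is measured by
\[
\kappa(C):=\sup\left\{\frac{h^0(E\otimes L)}{\rk E}\colon E \text{ semistable of slope } g-1,\ L\in\Pic^0(C) \text{ general}\right\}.
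\]
Clifford's theorem for semistable bundles \cite[Theorem~2.1]{bgn} gives $\kappa(C)\le (g+1)/2$. That theorem has many refinements (see e.g.~\cite{ln}), but they do not use the generality of $L$, and we know of no earlier bound on $\kappa(C)$ that is sublinear in $g$. We determine $\kappa(C)$ up to an additive error of $1/2$.

\begin{theoremNL}[Theorem~\ref{Thm: kappa}]
For every smooth curve $C$ of genus $g\geq 1$ in characteristic $0$,
\begin{equation}\label{Eqn: IntroKappa}
\left|\,\kappa(C)-\sqrt{\frac{g}{8\pi}}\,\right|\le \frac12 .
\end{equation}
\end{theoremNL}

The upper bound holds in any characteristic, and Theorem~\ref{Thm: Gauss} extends it to all slopes. We also find that $\kappa(C)=1/4$ when $g=2$. We do not determine the exact value of $\kappa(C)$ for $g\geq 3$.

We do obtain an exact answer when all degrees are taken together. Write $L_d$ for a general line bundle of degree $d$, and $\{\mu\}$ for the fractional part of $\mu$.

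\begin{theoremNL}[Corollary~\ref{Cor: Variance} and Theorem~\ref{Thm: Raynaud}]
Let $E$ be a semistable bundle of rank $r$ and slope $\mu$. Then
\begin{equation}\label{Eqn: IntroSum}
\sum_{d\in\ZZ}\min\left\{h^0(E\otimes L_d),\,h^1(E\otimes L_d)\right\}\ \le\ r\left(\frac g8-\frac{\{\mu\}(1-\{\mu\})}{2}\right).
\end{equation}
In characteristic $0$, equality holds on every curve for Raynaud's bundle of rank $2^g$.
\end{theoremNL}

The constant $8\pi$ in \eqref{Eqn: IntroKappa} has the following origin. The second differences of the function $d\mapsto h^0(E\otimes L_d)/r$ form a probability distribution on $\ZZ$, which we introduce in Section~\ref{Section: Twists}. Inequality~\eqref{Eqn: IntroSum} says that its variance is at most $g/4$. For Raynaud's bundle it turns out to be the distribution of the number of heads in $g$ tosses of a fair coin, and $\sqrt{g/8\pi}$ is the mean of the positive part of a centered Gaussian variable of variance $g/4$.

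Both upper bounds come from Theorem~\ref{Thm: Main}, which we prove in Section~\ref{Section: Main}. The spaces $H^0(E\otimes L_d)$ form a sheaf on the Jacobian, and we compare the first Chern classes of these sheaves in two consecutive degrees. We do so on test curves that are \'etale over $C$, where evaluation of sections produces a subsheaf of a semistable bundle. This gives one inequality for each $d$, and in a suitable sum over $d$ the unknown Chern classes cancel. In Section~\ref{Section: Bounds} we extract the bounds for a single degree and show that they are sharp.

Several ingredients are borrowed. The study of general twists through Chern classes on the Jacobian goes back to Raynaud \cite{raynaud}. Our test curves are built from multiplication maps, as in Pardini's proof of the Severi inequality \cite{pardini} and in the cohomological rank functions of Jiang--Pareschi \cite{jp}. The comparison with the Gaussian distribution is an instance of Stein's method \cite{cgs}. Our computation for Raynaud's bundle rests on a vanishing theorem of Pareschi--Popa \cite{pp}. For hyperelliptic curves, similar binomial cohomology tables occur in the work of Eisenbud--Schreyer \cite{es}.

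\section{Conventions}

We work over an algebraically closed field. Its characteristic is arbitrary except in Sections~\ref{Subsection: Raynaud} and~\ref{Subsection: kappa}, where it is $0$. We fix a smooth connected projective curve $C$ of genus $g\geq1$ and a point $o\in C$. The letter $E$ denotes a vector bundle on $C$ of rank $r\geq 1$ and slope $\mu=\deg(E)/r$. For $t\in\RR$ we write $t_+:=\max\{t,0\}$.

Let $J:=\Pic^0(C)$, and let $\iota\colon C\to J$ be the map $x\mapsto \OO(x-o)$. We write $\PP$ for the \textbf{Poincar\'e bundle} on $C\times J$ that is trivial on $\{o\}\times J$. We use three standard facts.
\begin{enumerate}
\item[(P1)] For morphisms $\beta_1,\beta_2\colon B\to J$ we have $(1\times(\beta_1+\beta_2))^*\PP\cong(1\times\beta_1)^*\PP\otimes(1\times\beta_2)^*\PP$.
\item[(P2)] On $C\times C$ we have $(1\times\iota)^*\PP\cong\OO(\Delta-\{o\}\times C-C\times\{o\})$, where $\Delta$ is the diagonal.
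\item[(P3)] On numerical classes of divisors on $J$, translations act trivially and multiplication by an integer $n$ acts as $n^2$.
\end{enumerate}

The pullback of a semistable bundle under a connected \'etale Galois cover is semistable, because the maximal destabilizing subsheaf is Galois invariant and therefore descends. Conversely, a bundle is semistable if its pullback under some finite cover is.

\section{General twists}\label{Section: Twists}

Here we attach two kinds of invariants to $E$. The numerical invariants of Section~\ref{Subsection: Splitting} record the cohomology of its general twists. The sheaves of Section~\ref{Subsection: Sheaves} record how that cohomology varies over the Jacobian. We do not assume in this section that $E$ is semistable.

\subsection{The splitting type}\label{Subsection: Splitting}

\begin{definition}
For $d\in\ZZ$, let $h_d=h_d(E)$ be the minimum of $h^0(E\otimes L)$ over $L\in\Pic^d(C)$. It is attained on a dense open subset. Set
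\[
\rho_d:=h_d-h_{d-1},\qquad m_d:=\rho_d-\rho_{d-1}.
\]
We call the sequence $(m_j)_{j\in\ZZ}$ the \textbf{splitting type} of $E$.
\end{definition}

On the projective line, the same definition applied to $\bigoplus_j\OO(-j)^{\oplus m_j}$ returns the multiplicities $m_j$, which explains the name. Note that $\rho_d$ is the rank of the evaluation map $H^0(E\otimes L)\to (E\otimes L)|_x$ for a general pair $(L,x)\in\Pic^d(C)\times C$.

\begin{lemma}\label{Lemma: Splitting}
The integers $m_j$ are nonnegative, and almost all of them vanish. They satisfy
\[
h_d=\sum_j (d+1-j)_+\,m_j,\qquad \sum_j m_j=r,\qquad \sum_j j\,m_j=r(g-\mu).
\]
\end{lemma}
\begin{proof}
Take a general triple $(L,x,y)\in\Pic^d(C)\times C\times C$. Inside $H^0(E\otimes L)$, the subspaces of sections vanishing at $x$ and at $y$ each have dimension $h_{d-1}$, and their intersection has dimension $h_{d-2}$. Hence $2h_{d-1}-h_{d-2}\le h_d$, that is, $m_d\geq0$.

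We have $h_d=0$ for $d\ll0$, and $h_d=r(\mu+d+1-g)$ for $d\gg0$ by Riemann--Roch. So almost all $m_j$ vanish, and summing twice gives the first formula. The other two follow by taking $d\gg 0$ in it.
\end{proof}

\begin{definition}
Let $X=X_E$ be a random variable that takes the value $x_j:=j-g+\mu$ with probability $m_j/r$. For $d\in\ZZ$, set
\[
T_d:=-\sum_{j\le d}x_j\,m_j .
\]
\end{definition}

We write $\EE$ for expectation. By Lemma~\ref{Lemma: Splitting} we have $\EE X=0$ and
\begin{align}
h_d&=r\cdot\EE\,(\mu+d+1-g-X)_+, \label{Eqn: hAsMean}\\
T_d&=h_{d-1}-(\mu+d-g)\,\rho_d. \label{Eqn: TAsh}
\end{align}
Since $X$ has mean zero, the numbers $T_d$ are nonnegative and vanish for $|d|\gg0$. Since $T_{j-1}-T_j=x_jm_j$, summation by parts shows that every function $f\colon\RR\to\RR$ satisfies
\begin{equation}\label{Eqn: ByParts}
r\cdot\EE\,[Xf(X)]=\sum_d\bigl(f(x_{d+1})-f(x_d)\bigr)\,T_d .
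\end{equation}

The variance of $X$ measures the total failure of vanishing.

\begin{lemma}\label{Lemma: SumOfMin}
For general line bundles $L_d\in\Pic^d(C)$ we have
\[
\sum_{d\in\ZZ}\min\left\{h^0(E\otimes L_d),\,h^1(E\otimes L_d)\right\}=\frac r2\Bigl(\EE X^2-\{\mu\}(1-\{\mu\})\Bigr).
\]
\end{lemma}
\begin{proof}
By Riemann--Roch, the term indexed by $d$ equals
\[
h_d-r(\mu+d+1-g)_+=\sum_j(d+1-j)_+\,m_j-r\,\bigl(d+1-(g-\mu)\bigr)_+ .
\]
For a real number $s$ and an integer $K\geq s$ we have
\[
\sum_{k\le K}(k-s)_+=\frac{(K-s)(K-s+1)+\{s\}(1-\{s\})}{2}.
\]
Apply this with $K\gg0$ to $s=j$ and to $s=g-\mu$. By Lemma~\ref{Lemma: Splitting} the terms involving $K$ cancel, and the stated formula remains.
\end{proof}

\subsection{Sheaves of sections}\label{Subsection: Sheaves}

\begin{definition}
For $d\in\ZZ$, set
\[
\HH_d:=\pr_{J*}\bigl(\pr_C^*E(d\cdot o)\otimes\PP\bigr).
\]
This is a torsion-free sheaf of rank $h_d$ on $J$. Define $c_d\in\mathbb{Q}$ by $\deg\iota^*\det\HH_d=-g\,c_d$.
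\end{definition}

The formation of $\HH_d$ does not commute with arbitrary base change, and a complete curve in $J$ need not avoid the locus where $h^0$ jumps. We will use the following substitute.

\begin{lemma}\label{Lemma: BaseChange}
Let $\beta_0\colon B\to J$ be a morphism from a smooth connected projective curve, and let $\beta=\beta_0+a$ for a general point $a\in J$. Then $\HH_d$ is locally free along $\beta(B)$, and
\[
\pr_{B*}\bigl(\pr_C^*E(d\cdot o)\otimes(1\times\beta)^*\PP\bigr)\cong\beta^*\HH_d .
\]
\end{lemma}
\begin{proof}
Choose a complex of vector bundles $K^0\to K^1$ on $J$ that computes the direct images of $\pr_C^*E(d\cdot o)\otimes\PP$ after any base change. Its kernel is $\HH_d$. The quotient $K^0/\HH_d$ embeds in $K^1$, so it is torsion-free. Hence $\HH_d$ is a subbundle of $K^0$ outside a closed subset $Z\subset J$ of codimension at least $2$.

The set $Z-\beta_0(B)$ has dimension at most $g-1$. So for general $a$ the image $\beta(B)$ avoids $Z$, and it also meets the open set where $h^0$ equals $h_d$. Then $\beta^*\HH_d$ is a subbundle of $\beta^*K^0$ that is contained in the kernel of $\beta^*K^0\to\beta^*K^1$ and has the same rank as that kernel. The two are therefore equal.
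\end{proof}

\section{An inequality for the splitting type}\label{Section: Main}

In this section we prove the inequality from which all our upper bounds follow. We first deduce it from a degree computation on certain test curves and derive the bound on the variance. We then construct the curves and carry out the computation.

\begin{theorem}\label{Thm: Main}
Let $E$ be semistable. Then every sequence of real numbers $(u_j)_{j\in\ZZ}$ satisfies
\begin{equation}\label{Eqn: Main}
\sum_{d}(u_d+u_{d+1})^2\,T_d\ \le\ g\sum_j u_j^2\,m_j .
\end{equation}
\end{theorem}
\begin{proof}
Fix $d\in\ZZ$ and a rational number $y$ whose denominator is invertible in the ground field. Construction~\ref{Construction} below provides a connected \'etale Galois cover $\pi\colon B\to C$, of some degree $N$, and a line bundle $\LL$ on $C\times B$ of degree $d$ on the fibers of $\pr_B$. Let $\Gamma\subset C\times B$ be the graph of $\pi$, which we identify with $B$. Set
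\[
H:=\pr_{B*}(\pr_C^*E\otimes\LL),\qquad H':=\pr_{B*}(\pr_C^*E\otimes\LL(-\Gamma)).
\]
Restriction to $\Gamma$ gives an exact sequence
\begin{equation}\label{Eqn: Evaluation}
0\to H'\to H\to\pi^*E\otimes\LL|_\Gamma .
\end{equation}
By Lemma~\ref{Lemma: Degrees}, the bundles $H$ and $H'$ have ranks $h_d$ and $h_{d-1}$, and
\begin{equation}\label{Eqn: Degrees}
\begin{aligned}
\deg H&=-N g\,y^2c_d,\\
\deg H'&=-N\bigl(g\,(1-y)^2c_{d-1}+h_{d-1}\bigr),\\
\deg\LL|_\Gamma&=N(d-2gy).
\end{aligned}
\end{equation}
Thus $H/H'$ is a subsheaf of rank $\rho_d$ of a semistable bundle of slope $N(\mu+d-2gy)$. Dividing the resulting bound on its degree by $N$, we find
\[
-g\,y^2c_d+g\,(1-y)^2c_{d-1}+h_{d-1}\ \le\ (\mu+d-2gy)\,\rho_d .
\]
Substitute $-2y=(1-y)^2-y^2-1$ on the right and use \eqref{Eqn: TAsh}. The inequality becomes
\begin{equation}\label{Eqn: OneStep}
T_d\ \le\ g\,(1-y)^2(\rho_d-c_{d-1})+g\,y^2(c_d-\rho_d).
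\end{equation}
The permitted values of $y$ are dense in $\RR$, so \eqref{Eqn: OneStep} holds for all real $y$.

We claim that $\rho_d-c_{d-1}$ and $c_d-\rho_d$ vanish for $|d|\gg0$. For $d\ll0$ this is clear, because $\HH_d=0$. For $d\gg0$, every twist of $E$ of degree $d-1$ has vanishing $H^1$, so the last map in \eqref{Eqn: Evaluation} is surjective. Then \eqref{Eqn: OneStep} is an equality for all $y$. Its left side is zero, and the polynomials $(1-y)^2$ and $y^2$ are linearly independent, which proves the claim.

Taking $y=u_{d+1}/(u_d+u_{d+1})$ in \eqref{Eqn: OneStep} gives
\[
(u_d+u_{d+1})^2\,T_d\ \le\ g\,u_d^2\,(\rho_d-c_{d-1})+g\,u_{d+1}^2\,(c_d-\rho_d),
\]
and by continuity this also holds when $u_d+u_{d+1}=0$. Now sum over $d$. By the claim, only finitely many terms are nonzero. The coefficient of $g\,u_j^2$ on the right is
\[
(\rho_j-c_{j-1})+(c_{j-1}-\rho_{j-1})=m_j,
\]
and we obtain \eqref{Eqn: Main}.
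\end{proof}

\begin{corollary}\label{Cor: Variance}
Let $E$ be semistable. Then $\EE X^2\le g/4$, and Inequality~\eqref{Eqn: IntroSum} holds. If $\mu=g-1$, then a general $L\in\Pic^0(C)$ satisfies
\begin{equation}\label{Eqn: Simple}
h^0(E\otimes L)\ \le\ r\cdot\min\left\{\frac{\sqrt g}{4},\ \frac g8\right\}.
\end{equation}
\end{corollary}
\begin{proof}
Equation~\eqref{Eqn: ByParts} with $f(x)=x$ gives $\sum_d T_d=r\cdot\EE X^2$. Taking all $u_j$ equal to $1$ in \eqref{Eqn: Main} yields $\EE X^2\le g/4$, and Lemma~\ref{Lemma: SumOfMin} turns this into \eqref{Eqn: IntroSum}.

If $\mu=g-1$, then \eqref{Eqn: hAsMean} reads $h_0/r=\EE(-X)_+=\frac12\EE|X|$. We have $\EE|X|\le(\EE X^2)^{1/2}$, and also $\EE|X|\le \EE X^2$ because $X$ takes integer values.
\end{proof}

It remains to supply the test curves used in the proof of Theorem~\ref{Thm: Main}.

\begin{construction}\label{Construction}
Write $y=\ell/n$, where $n\geq1$ is invertible in the ground field. Let $B$ be a connected component of the pullback along $\iota$ of the multiplication map $n\colon J\to J$. It comes with an \'etale Galois cover $\pi\colon B\to C$ and a morphism $\gamma\colon B\to J$ such that
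\[
n\gamma=\iota\circ\pi .
\]
For a general point $a\in J$, set
\[
\beta:=\ell\gamma+a,\qquad \LL:=(1\times\beta)^*\PP\otimes\pr_C^*\OO(d\cdot o).
\]
\end{construction}

\begin{lemma}\label{Lemma: Degrees}
For the family of Construction~\ref{Construction}, the bundles $H$ and $H'$ have ranks $h_d$ and $h_{d-1}$, and Equations~\eqref{Eqn: Degrees} hold.
\end{lemma}
\begin{proof}
Let $M$ be a line bundle on $J$. By (P3) we have $n^2\deg\gamma^*M=N\deg\iota^*M$. Applying (P3) again, for every $k\in\ZZ$ we get
\begin{equation}\label{Eqn: Quadratic}
\deg\,(k\gamma+a)^*M=N\,\frac{k^2}{n^2}\,\deg\iota^*M .
\end{equation}
Lemma~\ref{Lemma: BaseChange} gives $H\cong\beta^*\HH_d$. This bundle has rank $h_d$, and its degree follows from \eqref{Eqn: Quadratic} with $k=\ell$ and $M=\det\HH_d$.

Next, set $\beta':=\beta-\iota\circ\pi=(\ell-n)\gamma+a$. By (P1) and (P2),
\[
\LL(-\Gamma)\cong(1\times\beta')^*\PP\otimes\pr_C^*\OO((d-1)\cdot o)\otimes\pr_B^*\pi^*\OO(-o).
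\]
Since $a$ is general, Lemma~\ref{Lemma: BaseChange} applies to $\beta'$ as well, so $H'\cong\beta'^*\HH_{d-1}\otimes\pi^*\OO(-o)$. This bundle has rank $h_{d-1}$. The first factor has degree $-Ng(1-y)^2c_{d-1}$ by \eqref{Eqn: Quadratic}, and tensoring by the second lowers the degree by $Nh_{d-1}$.

Finally, for a morphism $\alpha\colon B\to J$, let $\lambda(\alpha)$ be the degree of $(1\times\alpha)^*\PP$ on $\Gamma$. The function $\lambda$ is additive by (P1), and it vanishes on constant maps. By (P2),
\[
\lambda(\iota\circ\pi)=N(\Delta^2-2)=-2gN .
\]
Hence $\lambda(\gamma)=-2gN/n$ and $\lambda(\beta)=-2gNy$. Therefore $\deg\LL|_\Gamma=N(d-2gy)$.
\end{proof}

\section{The number of sections of a general twist}\label{Section: Bounds}

We now use Theorem~\ref{Thm: Main} to bound the number of sections in a single degree. We then compare the bound with Raynaud's example and with Faltings' criterion for semistability.

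Set $\sigma:=\sqrt g/2$, and let $Z$ be a Gaussian random variable with mean $0$ and variance $\sigma^2$. Define
\[
G(t):=\EE\,(t-Z)_+=\sqrt{\frac{2}{\pi g}}\int_{-\infty}^t(t-z)\,e^{-2z^2/g}\,dz .
\]
In particular $G(0)=\sqrt{g/8\pi}$.

\begin{theorem}\label{Thm: Gauss}
Let $E$ be semistable of rank $r$ and slope $\mu$. Then a general $L\in\Pic^0(C)$ satisfies
\[
h^0(E\otimes L)\ \le\ r\left(G(\mu+1-g)+\frac12\right).
\]
\end{theorem}
\begin{proof}
Put $t:=\mu+1-g$ and $\varphi(x):=\frac12|t-x|$. The difference $(t-x)_+-\varphi(x)$ is an affine function of $x$, and both $X$ and $Z$ have mean zero. So \eqref{Eqn: hAsMean} gives
\[
h_0/r-G(t)=\EE\varphi(X)-\EE\varphi(Z).
\]
Consider the function
\[
f(x):=\int_0^1\EE\,\varphi'\bigl(sx+\sqrt{1-s^2}\,Z\bigr)\,ds .
\]
It is bounded and nondecreasing, because $\varphi'$ is. Differentiating $\EE\,\varphi(sx+\sqrt{1-s^2}\,Z)$ with respect to $s$ and integrating by parts in $Z$, we see that $f$ solves Stein's equation
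\[
xf(x)-\sigma^2f'(x)=\varphi(x)-\EE\varphi(Z).
\]
Therefore
\begin{equation}\label{Eqn: Stein}
h_0/r-G(t)=\EE\,[Xf(X)]-\sigma^2\,\EE f'(X).
\end{equation}
For any Lipschitz function $\varphi$, the derivative of the bounded solution of Stein's equation is Lipschitz with constant at most $2\|\varphi'\|_\infty/\sigma^2$. This is \cite[Lemma~2.4]{cgs}, rescaled from the case $\sigma=1$. In our case the constant is at most $1/\sigma^2$.

Now define
\[
u_j:=\frac12\sqrt{\max\{f(x_{j+1})-f(x_j),\ f(x_j)-f(x_{j-1})\}} .
\]
Both $u_d^2$ and $u_{d+1}^2$ are at least $\frac14(f(x_{d+1})-f(x_d))$, so
\[
(u_d+u_{d+1})^2\geq f(x_{d+1})-f(x_d).
\]
The Lipschitz bound on $f'$ gives $4u_j^2\le f'(x_j)+1/(2\sigma^2)$. Using \eqref{Eqn: ByParts}, the nonnegativity of $T_d$ and Theorem~\ref{Thm: Main}, we obtain
\[
\EE\,[Xf(X)]\ \le\ \frac1r\sum_d(u_d+u_{d+1})^2\,T_d\ \le\ \frac{\sigma^2}{r}\sum_j4u_j^2\,m_j\ \le\ \sigma^2\,\EE f'(X)+\frac12 .
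\]
Together with \eqref{Eqn: Stein}, this proves the theorem.
\end{proof}

\subsection{The bundle of Raynaud}\label{Subsection: Raynaud}

In this subsection and the next, the characteristic is $0$. Let $\Theta\subset J$ be a theta divisor, with class $\theta$, and set $M:=\OO(2\Theta)$. Following \cite{raynaud}, define
\[
R:=\bigl(\pr_{C*}(\pr_J^*M\otimes\PP)\bigr)^\vee .
\]
Its fiber at $x\in C$ is $H^0(J,M\otimes\PP_x)^\vee$, where $\PP_x:=\PP|_{\{x\}\times J}$. So $R$ has rank $2^g$.

We recall why $R$ is semistable. Identify $J$ with its dual by means of $\theta$. Then $R^\vee$ is the restriction of the Fourier--Mukai transform $\widehat M$ to an Abel--Jacobi curve, up to sign. By \cite[Proposition~3.11]{mukai}, the pullback of $\widehat M$ under multiplication by $2$ is a direct sum of copies of $M^{-1}$. Hence $R$ becomes a direct sum of copies of one line bundle on an \'etale Galois cover of $C$, and so it is semistable. The same description gives $c_1(\widehat M)/2^g=-\theta/2$, so $R$ has slope $g/2$.

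\begin{theorem}\label{Thm: Raynaud}
The splitting type of $R$ is $m_j=\binom gj$. Equivalently,
\[
\sum_d h_d(R)\,z^d=\frac{(1+z)^g}{(1-z)^2}.
\]
In particular $\EE X_R^2=g/4$, and equality holds in \eqref{Eqn: IntroSum} for $E=R$.
\end{theorem}
\begin{proof}
Set $b_d:=\sum_{j\le d}\binom gj$. We first show that $\rho_d\geq b_d$ for all $d$. There is nothing to prove for $d<0$.

For $\xi\in J$, restrict the evaluation map $\pr_C^*R^\vee\to\pr_J^*M\otimes\PP$ to $C\times\{\xi\}$. This gives a section $s_\xi\in H^0(R\otimes\xi)$, defined up to a nonzero scalar. Its value at $x$ is the linear form on $H^0(J,M\otimes\PP_x)$ given by evaluation at $\xi$.

Let $d\geq 0$, and let $(L,x)\in\Pic^d(C)\times C$ be general. For each effective divisor $D$ of degree $d$ not containing $x$, we may regard $s_{L(-D)}$ as a section of $R\otimes L$. Its value at $x$ is again evaluation at $L(-D)$, up to a nonzero scalar. The points $L(-D)$ are dense in $Y:=L-W_d\subset J$, where $W_d\subset\Pic^d(C)$ is the locus of effective classes. It follows that
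\[
\rho_d\ \geq\ \rk\Bigl(H^0(J,M\otimes\PP_x)\to H^0(Y,(M\otimes\PP_x)|_Y)\Bigr).
\]
By Lemma~\ref{Lemma: Restriction} below, the right side equals $b_d$.

For $e\gg0$, Riemann--Roch gives
\[
\sum_{d\le e}\rho_d=h_e(R)=2^g\left(e+1-\frac g2\right)=\sum_j(e+1-j)\binom gj=\sum_{d\le e}b_d .
\]
So $\rho_d=b_d$ for all $d$, which gives the splitting type. The last assertion follows from Lemma~\ref{Lemma: SumOfMin}.
\end{proof}

\begin{lemma}\label{Lemma: Restriction}
Let $d\geq0$ and $L\in\Pic^d(C)$, and let $M'$ be a line bundle of class $2\theta$ on $J$. The restriction map from $H^0(J,M')$ to $Y=L-W_d$ has rank $\sum_{j\le d}\binom gj$.
\end{lemma}
\begin{proof}
For $d=0$ this holds because $M'$ is globally generated. For $d\geq g$ it holds because $Y=J$.

Let $1\le d\le g-1$. Pareschi and Popa prove in \cite[Section~4]{pp} that the ideal sheaf of $W_d$ is strongly $3$-$\Theta$-regular. This means that its twist by any line bundle of class $2\theta$ has no higher cohomology. The same then holds for the ideal sheaf of $Y$. Hence the restriction map is surjective, $M'|_Y$ has no higher cohomology, and the rank is $\chi(Y,M'|_Y)$.

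Since $W_d$ has rational singularities \cite{kempf}, we may compute this Euler characteristic on the symmetric product $C^{(d)}$. Let $\eta$ be the class of the divisor $o+C^{(d-1)}$, and write $z=1-e^{-\eta}$. Macdonald's formulas \cite{macdonald} give $\eta^{d-i}\theta^i=g!/(g-i)!$ and
\[
\td(C^{(d)})=\left(\frac{\eta}{z}\right)^{d-g+1}\exp\left(\theta\Bigl(\frac{1-z}{z}-\frac1\eta\Bigr)\right).
\]
The intersection numbers show that, for power series $P$ and $Q$ in $\eta$, the integral of $Pe^{\theta Q}$ is the coefficient of $\eta^d$ in $P(1+\eta Q)^g$. We apply this with $Q=2+(1-z)/z-1/\eta$, for which $1+\eta Q=\eta(1+z)/z$. The Hirzebruch--Riemann--Roch theorem gives
\[
\chi(Y,M'|_Y)=\Res_{\eta=0}\frac{(1+z)^g}{z^{d+1}}\,d\eta=\Res_{z=0}\frac{(1+z)^g}{z^{d+1}(1-z)}\,dz=\sum_{j\le d}\binom gj . \qedhere
\]
\end{proof}

\begin{remark}\label{Remark: AllSlopes}
The twists of $R$ show that Theorem~\ref{Thm: Gauss} is sharp up to an error of $r$ at every slope in $g/2+\ZZ$. Indeed, for $R$ we have
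\begin{equation}\label{Eqn: TRaynaud}
T_d=\sum_{j\le d}\left(\frac g2-j\right)\binom gj=\frac g2\binom{g-1}{d}.
\end{equation}
Write $X_R=S+V-g/2$, where $S$ counts the heads in $g-1$ fair tosses and $V\in\{0,1\}$ is one more toss. Let $X'=S+U-g/2$, with $U$ independent and uniform on $[0,1]$. Then \eqref{Eqn: ByParts} reads $\EE[X_Rf(X_R)]=\sigma^2\,\EE f'(X')$, and $\EE|X_R-X'|=1/2$. Twisting by a line bundle does not change $X_R$. So \eqref{Eqn: Stein} and the Lipschitz bound on $f'$ give
\[
\left|\,2^{-g}h_d(R)-G(d+1-g/2)\,\right|\le\frac12\qquad\text{for all } d\in\ZZ .
\]
\end{remark}

\subsection{Bundles without a theta divisor}\label{Subsection: kappa}

We can now estimate the constant $\kappa(C)$ defined in the introduction.

\begin{theorem}\label{Thm: kappa}
We have $\bigl|\kappa(C)-\sqrt{g/8\pi}\bigr|\le1/2$. If $g=2$, then $\kappa(C)=1/4$.
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{Thm: Gauss} with $\mu=g-1$. For the lower bound, let $n:=\lfloor g/2\rfloor$. By \eqref{Eqn: TRaynaud} and Wallis' inequality,
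\[
\tau:=\EE\,(-X_R)_+=\frac{T_n}{2^g}=\frac g4\cdot\frac{1}{4^n}\binom{2n}{n}\ \geq\ \frac{g}{\sqrt{8\pi(2n+1)}} .
\]

Suppose that $g$ is even. The bundle $R((n-1)\cdot o)$ is semistable of slope $g-1$, so \eqref{Eqn: hAsMean} gives
\[
\kappa(C)\geq\tau\geq\sqrt{\frac{g-1}{8\pi}}>\sqrt{\frac g{8\pi}}-\frac12 .
\]
For $g=2$ we have $\tau=1/4$, which matches the upper bound \eqref{Eqn: Simple}.

Suppose that $g$ is odd, so that $\tau\geq\sqrt{g/8\pi}$. The map $H^1(\OO(-o))\to H^1(\OO(o))$ goes from a space of dimension $g$ to one of dimension $g-1$. A nonzero element of its kernel defines a nonsplit extension
\[
0\to\OO\to F\to\OO(o)\to0
\]
that splits over the subsheaf $\OO(-o)\subset\OO(o)$. Thus $F$ contains $\OO\oplus\OO(-o)$. It is stable, since a line subbundle of positive degree would split the extension.

Set $e:=(g-3)/2$ and $E:=R\otimes F(e\cdot o)$. This bundle has rank $2^{g+1}$ and slope $g-1$. It is semistable, because on an \'etale Galois cover it becomes a direct sum of copies of a twist of the pullback of $F$. It contains $R(e\cdot o)\oplus R((e-1)\cdot o)$. By \eqref{Eqn: hAsMean},
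\[
\kappa(C)\ \geq\ \frac{h_e(R)+h_{e-1}(R)}{2^{g+1}}=\frac12\,\EE\left(-\frac12-X_R\right)_++\frac12\,\EE\left(-\frac32-X_R\right)_+ .
\]
The variable $X_R$ is negative with probability $1/2$, so $\EE(-s-X_R)_+\geq\tau-s/2$ for $s\geq0$. We conclude that $\kappa(C)\geq\tau-1/2\geq \sqrt{g/8\pi}-1/2$.
\end{proof}

\subsection{The criterion of Faltings}

Faltings \cite{faltings} showed that $E$ is semistable if and only if $E\otimes F$ has no cohomology for some nonzero bundle $F$. The rank of the bundle $F$ in his theorem depends on $r$. Our results give an approximate version in which the rank of $F$ does not depend on $r$.

\begin{corollary}
Let $E$ be semistable of rank $r$ and slope $\mu$. Let $k\geq1$ be an integer that is invertible in the ground field and satisfies $k\mu\in\ZZ$. Then there is a semistable bundle $F$ of rank $k$ with $\chi(E\otimes F)=0$ and
\[
\frac{h^0(E\otimes F)}{\rk(E\otimes F)}\ \le\ \frac14\sqrt{\frac gk}.
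\]
\end{corollary}
\begin{proof}
Choose a connected cyclic \'etale cover $\pi\colon C'\to C$ of degree $k$. Its genus is $g'=k(g-1)+1\le kg$, and $\pi^*E$ is semistable of slope $k\mu$. Let $L$ be a general line bundle on $C'$ of degree $g'-1-k\mu$, and set $F:=\pi_*L$. The bundle $F$ is semistable because $\pi^*F$ is a direct sum of line bundles of equal degree. By the projection formula, $E\otimes F$ has the same cohomology as $\pi^*E\otimes L$. Inequality~\eqref{Eqn: Simple} on $C'$ gives $h^0(E\otimes F)\le r\sqrt{kg}/4$.
\end{proof}

Conversely, suppose that $E$ has a subbundle $E'$ of slope greater than $\mu$. Then Riemann--Roch gives $h^0(E\otimes F)\geq(\deg E'-\mu\rk E')\rk F$ whenever $\chi(E\otimes F)=0$. So the conclusion of the corollary, for arbitrarily large $k$, characterizes semistability.

\end{document}
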